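\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,appendix,enumitem}
\usepackage[authoryear]{natbib}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sep}{Sep}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Optimal Separation of Several Sets on the Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
L\'evy's isoperimetric inequality says that two subsets of the sphere at a given distance are largest when they are opposite caps. The same question for $k$ sets is the problem of computing Gromov's separation distance of the sphere. We solve it on $\Sn$ for every $k$ and every $n\ge 2k-2$. The measures of the sets are arbitrary, and each pair may have its own distance, provided that the distances are the edge lengths of a spherical simplex. Each extremal set is an intersection of $k-1$ caps, and its measure is a multivariate Student probability. For equal measures and equal distances, the extremal sets are the eroded cells of the regular simplex partition. The proof deforms a maximizer by Lorentz transformations, one for each pair of sets, and needs no regularity theory for the boundaries. As applications, we determine the best possible worst-class robustness of a $k$-class classifier on the sphere, and we prove a Brunn--Minkowski inequality for several separated sets in Euclidean space.
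\end{abstract}

\section{Introduction}
\label{sec_intro}

Concentration of measure expresses the fact that large subsets of a high-dimensional space cannot be far apart. Let $\mu$ be the uniform probability measure on the unit sphere $\Sn\subset\R^{n+1}$, and let $d$ be the geodesic distance. For $\kappa_1,\dots,\kappa_k>0$, the separation distance of \citet[Chapter $3\frac12$]{gromov} is
\[
\Sep(\Sn;\kappa_1,\dots,\kappa_k)=\sup\Big\{\min_{i\ne j}d(A_i,A_j):\ \mu(A_i)\ge\kappa_i\text{ for all }i\Big\}.
\]
For $k=2$, the supremum is attained by opposite caps. This is the isoperimetric inequality of \cite{levy} and \cite{schmidt}. For $k\ge3$, caps are far from optimal, since one of any three disjoint caps has measure exponentially small in $n$.

Classification gives a concrete form of the question. Suppose that a rule assigns one of $k$ labels to each point of the sphere, and call a point robust if no perturbation of size less than $\eps$ changes its label. The robust points of different classes are at distance at least $2\eps$. To find the rule that gives every class as many robust points as possible is therefore to compute the separation distance. Bounds on robustness have been obtained by applying an isoperimetric inequality to one set at a time \citep{gilmer,fawzi}, which ignores the competition among the classes.

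The separation of several sets has been studied mainly through the spectrum of the Laplacian. \cite{cgy} bounded it in terms of the higher eigenvalues, and \cite{funano} and \cite{gozlan} developed this connection further. A systematic account is in \cite{shioya}. These estimates hold on very general spaces, but they do not identify extremal sets. The limiting case in which the sets are points was solved by \cite{rankin}: for $k\le n+2$, the regular simplex is optimal.

The closest earlier work concerns the other limiting case, in which the distances tend to zero. This is the multi-bubble problem of partitioning a space with least interface area. \cite{hmrr} solved it for two bubbles in $\R^3$, and \cite{mn22} solved it in Gauss space. \cite{mn25} proved a structure theorem for minimizers on the sphere and settled the cases of up to four bubbles; see also the survey of \cite{milman}. A recent preprint \citep{clusters} proves L\'evy--Gromov perimeter inequalities for clusters. For two sets, one passes from perimeter to distance by integration. For more sets this step is not available, because the sets no longer form a partition once the gaps between them have positive width. We know of no published exact result at positive distance for $k\ge3$ sets of positive measure.

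There are two main difficulties. Symmetrization moves two sets toward opposite poles, and it has no evident analogue for $k$ sets. In addition, a maximizer is only known to consist of closed sets, which may have many components and may touch in any pattern. We meet the first difficulty with a deformation that preserves all pairwise constraints exactly, and whose average second variation has a sign. We meet the second by adding to the objective a small linear term that favors one position of the expected solution. The second variation then forces all contacts into the directions that they have in that solution, so no classification of patterns is needed.

Several ingredients are borrowed. The reflection symmetry obtained from the Borsuk--Ulam theorem is a standard device for bubbles \citep{hutchings}. Testing stability with a family of odd variations and taking a trace is an idea of \cite{mn25}. Our treatment of corners follows the covariance comparison of \cite{slepian}, and we integrate along geodesics with the needle decomposition of \cite{klartag}.

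Section \ref{sec_model} describes the extremal configurations and the deformation. Section \ref{sec_thm} states the main results. Section \ref{sec_ex} works out examples, Section \ref{sec_app} gives two applications, and Section \ref{sec_dis} lists what remains open. The two theorems are proved in the appendices.

\section{Configurations and Deformation}
\label{sec_model}

\subsection{Standard configurations}

Fix $k\ge2$ and numbers $r_{ij}=r_{ji}\in(0,\pi)$ for $i\ne j$. A tuple $A=(A_1,\dots,A_k)$ of closed subsets of $\Sn$ is \emph{admissible} if $d(x,x')\ge r_{ij}$ for all $x\in A_i$, $x'\in A_j$ and $i\ne j$. Taking closures preserves these inequalities, so there is no loss in considering closed sets.

Suppose that $P_1,\dots,P_k\in\Sn$ are linearly independent and $d(P_i,P_j)=r_{ij}$. Let
\[
t_{ij}=\frac{P_j-\cos r_{ij}\,P_i}{\sin r_{ij}}
\]
be the unit tangent vector at $P_i$ that points to $P_j$. For $b\in(0,\infty)^k$, the \emph{standard configuration} $G(b)$ consists of the sets
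\begin{equation}
\label{eq_G}
G_i(b)=\Big\{x:\ \|x-P_j\|^2\ge\|P_i-P_j\|^2+\frac{b_j}{b_i}\|x-P_i\|^2\ \text{ for all }j\ne i\Big\},
\end{equation}
where $x$ ranges over $\Sn$ and $\|\cdot\|$ is the Euclidean norm. We write $v_i(b)=\mu(G_i(b))$. With $R_i=1/b_i$ and $z_i=R_iP_i$, expanding the squares gives
\begin{equation}
\label{eq_Glin}
G_i(b)=\{x\in\Sn:\ \ip{x-P_i}{z_i-z_j}\ge0\ \text{ for all }j\ne i\}.
\end{equation}
Thus $G_i(b)$ is an intersection of $k-1$ caps whose boundaries pass through $P_i$. The angular radius $\alpha_{ij}$ of the cap with index $j$ satisfies
\begin{equation}
\label{eq_alpha}
\cot\alpha_{ij}=\frac{b_j/b_i-\cos r_{ij}}{\sin r_{ij}} .
\end{equation}

\subsection{A deformation that preserves separation}
\label{subsec_def}

Let $A$ be an admissible tuple of nonempty sets. For $i\ne j$, define
\[
E_{ij}=\{y:\ d(y,A_j)\le d(y,A_i)\},\qquad f_{ij}=d(\cdot,E_{ij})-d(\cdot,E_{ji}),\qquad u_{ij}=f_{ij}-r_{ij}/2 .
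\]
The closed sets $E_{ij}$ and $E_{ji}$ cover the sphere, so $f_{ij}=-f_{ji}$ is $1$-Lipschitz. It equals $d(\cdot,E_{ij})$ where it is positive. For $x\in A_i$ and $y\in E_{ij}$,
\begin{equation}
\label{eq_chain}
r_{ij}\le d(x,y)+d(y,A_j)\le d(x,y)+d(y,A_i)\le 2d(x,y),
\end{equation}
and hence $u_{ij}\ge0$ on $A_i$.

Fix a unit vector $e$ and write $\rho(x)=\ip{x}{e}$. Let $\xi$ be a small vector in the span of $P_1,\dots,P_k$, and let $\xi_{ij}$ be its projection on the plane spanned by $P_i$ and $P_j$. On the direct sum of $\R^{n+1}$ and this plane, let $B_{ij}=B_{ji}$ be the exponential of the linear map
\[
(x,P)\mapsto\big(\ip{P}{\xi_{ij}}\,e,\ \rho(x)\,\xi_{ij}\big).
\]
It preserves the bilinear form $\ip{x}{x'}-\ip{P}{P'}$; such maps are the transformations of Lie sphere geometry \citep{cecil}. For $x\in\Sn$, write $(\tilde x,\tilde P)=B_{ij}(x,P_i)$, so that $\|\tilde x\|=\|\tilde P\|$. Put $X_{ij}(x)=\tilde x/\|\tilde x\|$, and let $\varphi_{ij}(x)$ be the angle from $P_i$ to $\tilde P$, counted positively toward $P_j$. The deformed sets are
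\begin{equation}
\label{eq_def}
A_i^\xi=\{x:\ u_{ij}(X_{ij}(x))+\varphi_{ij}(x)\ge0\ \text{ for all }j\ne i\}.
\end{equation}

The tuple $A^\xi$ is admissible. Indeed, let $x\in A_i^\xi$, $x'\in A_j^\xi$ and $(\tilde x',\tilde P')=B_{ij}(x',P_j)$. Since $f_{ij}$ is $1$-Lipschitz, the angle between $\tilde x$ and $\tilde x'$ is at least $r_{ij}-\varphi_{ij}(x)-\varphi_{ji}(x')$. This is the angle between $\tilde P$ and $\tilde P'$. Hence $\ip{\tilde x}{\tilde x'}\le\ip{\tilde P}{\tilde P'}$, and invariance of the form gives $\ip{x}{x'}\le\cos r_{ij}$.

\section{Theoretical Properties of Standard Configurations}
\label{sec_thm}

We use the following conditions.
\begin{enumerate}[label={(C\arabic*)}]
\item The $k\times k$ matrix with unit diagonal and off-diagonal entries $\cos r_{ij}$ is positive definite.
\item The dimension satisfies $n\ge 2k-2$.
\end{enumerate}
Under these conditions, the points $P_i$ exist and are unique up to an isometry. If all distances equal $r$, then (C1) says that $r<r_k:=\arccos(-1/(k-1))$. This is no restriction. If $r\ge r_k$, then any $k$ unit vectors at mutual distance at least $r$ sum to zero, so nonempty admissible sets are single points.

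First, we describe the standard configurations. Let $F_n(\cdot\,;C)$ be the distribution function of the multivariate Student law with $n$ degrees of freedom and scale matrix $C$. Let $C^{(i)}=(\ip{t_{ij}}{t_{il}})_{j,l\ne i}$, which is positive definite.

\begin{theorem}
\label{thm1}
Assume (C1) and (C2). For every $b\in(0,\infty)^k$, the tuple $G(b)$ is admissible, and
\begin{equation}
\label{eq_student}
v_i(b)=F_n\Big(\Big(\sqrt n\,\frac{\cos r_{ij}-b_j/b_i}{\sin r_{ij}}\Big)_{j\ne i};\ C^{(i)}\Big)>0 .
\end{equation}
Furthermore, if $v_i(b')\ge v_i(b)$ for all $i$, then $b'$ is a multiple of $b$.
\end{theorem}

Next, we compare an arbitrary admissible tuple with the standard ones. This is our main result.

\begin{theorem}
\label{thm2}
Assume (C1) and (C2). Let $A_1,\dots,A_k\subset\Sn$ be measurable sets of positive measure with $d(A_i,A_j)\ge r_{ij}$ for all $i\ne j$. Then there is $b\in(0,\infty)^k$ such that
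\[
\mu(A_i)\le\mu(G_i(b)),\qquad i=1,\dots,k .
\]
\end{theorem}

\begin{remark}
Every standard configuration is extremal. By the two theorems, if $A$ is admissible and $\mu(A_i)\ge v_i(b)$ for all $i$, then equality holds for all $i$.
\end{remark}

\begin{remark}
For $k=2$, the sets $G_1(b)$ and $G_2(b)$ are opposite caps at distance $r_{12}$, and Theorem \ref{thm2} is L\'evy's inequality. That inequality is not used in the proof.
\end{remark}

When all distances equal $r$, write $v_i(r,b)$ for the quantity in \eqref{eq_student}. The off-diagonal entries of $C^{(i)}$ are then $\cos r/(1+\cos r)$. Theorems \ref{thm1} and \ref{thm2} give the separation distance.

\begin{corollary}
\label{cor_sep}
Let $n\ge2k-2$, and let $\kappa_1,\dots,\kappa_k>0$ have sum less than one. Then
\[
\Sep(\Sn;\kappa_1,\dots,\kappa_k)=\sup\{r\in(0,r_k):\ \text{some $b$ has } v_i(r,b)\ge\kappa_i\text{ for all }i\}.
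\]
\end{corollary}

\section{Examples}
\label{sec_ex}

\subsection{Balanced sets}

Let all distances equal $r<r_k$, and take $b=(1,\dots,1)$. After a rotation, \eqref{eq_Glin} becomes
\[
G_i=\{x\in\Sn:\ x_i-x_j\ge\sqrt2\,\sin(r/2)\ \text{ for all }j\le k,\ j\ne i\}.
\]
This set is obtained from a cell of the regular simplex partition by removing the points at distance less than $r/2$ from its boundary. Denote its measure by $\kappa_{n,k}(r)$. For any other $b$, an index $i$ that minimizes $b_i$ has $v_i(r,b)\le\kappa_{n,k}(r)$ by \eqref{eq_student}. Thus, for $n\ge2k-2$, any $k$ sets at mutual distance at least $r$ satisfy the sharp bound
\begin{equation}
\label{eq_bal}
\min_i\mu(A_i)\le\kappa_{n,k}(r).
\end{equation}

\subsection{Unbalanced sets}

Keep the distances equal, and take $b=(\beta,1,\dots,1)$. The sets $G_2,\dots,G_k$ are congruent. The set $G_1$ is an intersection of $k-1$ equal caps, which by \eqref{eq_alpha} are smaller than hemispheres exactly when $\beta\cos r<1$. As $\beta$ increases, $v_1$ increases and the other measures decrease. For $r<\pi/2$ and large $\beta$, the set $G_1$ is the complement of a union of overlapping caps that contain the other sets. This resembles a standard bubble cluster with thick walls.

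\section{Application}
\label{sec_app}

We first return to classification. Let $n\ge2k-2$ and $0<2\eps<r_k$. For any rule with $k$ labels, the robust points of the classes form closed sets at mutual distance at least $2\eps$. By \eqref{eq_bal}, the robust points of some class have measure at most $\kappa_{n,k}(2\eps)$. The rule that returns the index of the largest of $x_1,\dots,x_k$ attains this value in every class. Hence a linear classifier has the best worst-class robustness among all rules.

The second application is Euclidean. For a single set, the Brunn--Minkowski inequality says that a ball has the smallest neighborhoods among sets of its volume. We extend this statement to several separated sets. Let $\mathbb B$ be the open unit ball of $\R^n$, and let $|\cdot|$ denote volume.

\begin{corollary}
\label{cor_euc}
Let $n\ge2k-2$, let $Q_1,\dots,Q_k\in\R^n$ be affinely independent, and put $s_{ij}=\|Q_i-Q_j\|$. Let $A_1,\dots,A_{k-1}\subset\R^n$ be compact sets of positive volume, with $A_i$ and $A_j$ at distance at least $s_{ij}$. Then there is $b$, with $0<b_i<b_k$ for $i<k$, such that the sets $G_i\subset\R^n$ given by \eqref{eq_G} with $Q$ in place of $P$ satisfy
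\[
|A_i|\le|G_i|\quad(i<k),\qquad \Big|\bigcup_{i<k}(A_i+s_{ik}\mathbb B)\Big|\ge|\R^n\setminus G_k| .
\]
\end{corollary}

The bound is sharp, since \eqref{eq_sepproof} below shows that $G_i$ and $G_j$ are at distance at least $s_{ij}$ for all $i\ne j$.

\begin{proof}
Fix $o\in\Sn$ and let $\Phi_\tau(x)=\exp_o(\tau x)$. On bounded sets, this map multiplies distances by $\tau(1+O(\tau^2))$. Put $P_i=\Phi_\tau((1-\tau)Q_i)$, and let $U$ be the union in the statement. For small $\tau$, the $P_i$ are linearly independent, and the sets $\Phi_\tau(A_1),\dots,\Phi_\tau(A_{k-1})$ and $\Sn\setminus\Phi_\tau(U)$ are admissible for the distances $d(P_i,P_j)$. Theorem \ref{thm2} gives a vector $b(\tau)$, which we normalize to have sum one.

Every set of the standard configuration has measure at least a constant times $\tau^n$, so every $\alpha_{ij}$ is at least a constant times $\tau$. The complement of the last set has measure $O(\tau^n)$, so $\pi-\alpha_{kj}=O(\tau)$. By \eqref{eq_alpha}, a subsequence of $b(\tau)$ converges to some $b$ with $0<b_j<b_k$ for $j<k$. Moreover, the first $k-1$ sets and the complement of the last stay within distance $O(\tau)$ of $o$. The inequalities \eqref{eq_G}, divided by $\tau^2$, converge to their Euclidean versions, and the result follows by dominated convergence.
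\end{proof}

\section{Discussion}
\label{sec_dis}

We have determined which measures can be attained by $k$ subsets of $\Sn$ with prescribed pairwise distances, under (C1) and (C2). In particular, this gives the separation distance of the sphere for every number of sets in all dimensions $n\ge2k-2$.

The standard configurations already exist for $n\ge k-1$. We expect them to be extremal in that whole range, but our proof does not show it. The full strength of (C2) is used only to find a hyperplane that contains $k-1$ given directions and bisects $k-1$ sets.

We have not proved that the standard configurations are the only extremal tuples. Distances that are not realized by points of a sphere are also outside our method. So is hyperbolic space, where the average over the deformation parameter would have to be taken with respect to an indefinite form.

\begin{appendices}
\renewcommand{\thesubsection}{\Alph{subsection}}
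\section*{Appendices}

\subsection{Proof of Theorem \ref{thm1}}

Let $x\in G_i(b)$ and $x'\in G_j(b)$. Put $a=x-P_i$, $a'=x'-P_j$, $p=P_i-P_j$ and $\lambda=b_j/b_i$. By \eqref{eq_G}, we have $2\ip{a}{p}\ge(\lambda-1)\|a\|^2$ and $-2\ip{a'}{p}\ge(\lambda^{-1}-1)\|a'\|^2$. Hence
\begin{equation}
\label{eq_sepproof}
\|x-x'\|^2=\|p\|^2+2\ip{a-a'}{p}+\|a-a'\|^2\ge\|p\|^2+\|\lambda^{1/2}a-\lambda^{-1/2}a'\|^2,
\end{equation}
which proves admissibility.

Let $Y=(x-\ip{x}{P_i}P_i)/(1-\ip{x}{P_i})$ be the stereographic projection of $x$ from $P_i$. Under $\mu$, it has density proportional to $(1+\|y\|^2)^{-n}$ on the $n$-dimensional space $P_i^\perp$. Thus $\sqrt n\,Y$ is a standard Student vector with $n$ degrees of freedom. The conditions \eqref{eq_Glin} read $\ip{Y}{t_{ij}}\le(\cos r_{ij}-b_j/b_i)/\sin r_{ij}$, which gives \eqref{eq_student}.

Finally, suppose that $b'$ is not a multiple of $b$, and let $i$ minimize $b_i'/b_i$. Then $b_j'/b_i'\ge b_j/b_i$ for all $j$, with strict inequality for some $j$. Since $F_n$ is strictly increasing in each argument, $v_i(b')<v_i(b)$.

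\subsection{Proof of Theorem \ref{thm2}}

The proof has four steps. We introduce a perturbed maximization problem, derive its first-order conditions, compute a second variation, and let the perturbation tend to zero.

\subsubsection*{Step 1: a perturbed problem}

Let $\kappa_i>0$ be the measures of the closures of the given sets. For large $\beta$, put
\[
\Psi_0(v)=-\beta^{-1}\log\sum_i\exp\{-\beta(v_i-\kappa_i)\}.
\]
Admissible tuples form a compact space under Hausdorff convergence, and the measure of a closed set is upper semicontinuous. Hence $\Psi_0(\mu(A_1),\dots,\mu(A_k))$ has a maximizer. Its vector of measures $v^*$ satisfies $v_i^*\ge\kappa_i-\beta^{-1}\log k>0$. Define
\[
\theta_i^*=\partial_i\Psi_0(v^*),\qquad R_i=(\theta_i^*)^{1/(n-1)},\qquad b_i=1/R_i,\qquad z_i=R_iP_i .
\]
We will show that
\begin{equation}
\label{eq_goal}
v_i^*=v_i(b),\qquad i=1,\dots,k .
\end{equation}
This is enough. By \eqref{eq_student}, the ratios $b_j/b_i$ then stay bounded as $\beta\to\infty$, and a subsequential limit of $b/\sum_ib_i$ satisfies $v_i(b)\ge\kappa_i$ for all $i$.

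Fix $\beta$, and let $\Psi(v)=\Psi_0(v)-\eta\|v-v^*\|^2$, where $\eta>0$ is so small that all partial derivatives of $\Psi$ are positive on $[0,2]^k$. Every admissible tuple that maximizes $\Psi$ has the measures $v^*$. Let $L$ be the span of the differences $z_i-z_j$, which has dimension $k-1$, and let $\Pi$ be the orthogonal projection on $L$. For small $\delta>0$, we maximize
\begin{equation}
\label{eq_obj}
\Psi\big(V_1(A_1),\dots,V_k(A_k)\big),\qquad V_i(A_i)=\int_{A_i}\big(1+\delta R_i\ip{\Pi z_i}{x}\big)\,d\mu(x).
\end{equation}
A maximizer $A$ exists as before. Its measures tend to $v^*$ as $\delta\to0$, so its sets are nonempty for small $\delta$.

We may assume that all $A_i$ are symmetric about a hyperplane $e^\perp$ that contains $L$. Indeed, the unit sphere of $L^\perp$ has dimension $n-k+1\ge k-1$ by (C2). By the Borsuk--Ulam theorem, it contains a vector $e$ such that $e^\perp$ bisects $V_i(A_i)$ for every $i<k$. Changing the sign of $e$ if necessary, at least half of $V_k(A_k)$ comes from $\{\rho\ge0\}$, where $\rho=\ip{\cdot}{e}$. Replace each $A_i$ by the union of $A_i\cap\{\rho\ge0\}$ and its mirror image. Reflecting one of two points of a hemisphere does not bring them closer, so the new tuple is admissible, and it is again a maximizer. After a rotation that fixes $L$, the vector $e$ does not depend on $\delta$.

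Next, for $i=1,\dots,k$ in turn, enlarge $A_i$ to $\{x:d(x,A_j)\ge r_{ij}\text{ for all }j\ne i\}$. The result is a symmetric maximizer in which no set can be enlarged. Define $u_{ij}$ from this tuple. Then
\begin{equation}
\label{eq_sat}
A_i=\{x:\ u_{ij}(x)\ge0\text{ for all }j\ne i\},
\end{equation}
because the sets on the right contain the $A_i$ and form an admissible tuple. Let $\theta_i>0$ be the $i$th partial derivative of $\Psi$ at this maximizer, and put
\[
g_i=\delta\theta_iR_i\Pi z_i,\qquad w_i(x)=\theta_i+\ip{g_i}{x}>0 .
\]
In Steps 2 and 3, $\delta$ is fixed, and $M$ denotes constants that do not depend on $\eps$ or on the needle.

\subsubsection*{Step 2: first-order conditions}

The first lemma compares the corners of $A_i$ with those of $G_i$.

\begin{lemma}
\label{lem_corner}
Let $j,l\ne i$ be distinct, and write $C_{jl}=\ip{t_{ij}}{t_{il}}\in(-1,1)$.
\begin{enumerate}[label=(\alph*)]
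\item Let $x\in A_i$ satisfy $u_{ij}(x)=u_{il}(x)=0$. If $-\nu$ and $-\nu'$ are initial directions of shortest geodesics from $x$ to $E_{ij}$ and to $E_{il}$, then $\ip{\nu}{\nu'}\le C_{jl}$.
\item Let $N_\eps$ be the set where $|u_{ij}|\le\eps$, $|u_{il}|\le\eps$, and $u_{im}\ge-\eps$ for all $m\ne i$. Then
\[
\int_{N_\eps}\big(\ip{\nabla u_{ij}}{\nabla u_{il}}-C_{jl}\big)_+\,d\mu=o(\eps^2).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
If $x\in A_i$ and $u_{ij}(x)=0$, then equality holds in \eqref{eq_chain} for every nearest point $y\in E_{ij}$. So the geodesic from $x$ to $y$ extends to a point $x_j\in A_j$ at distance $r_{ij}$ from $x$. With $x_l$ defined in the same way,
\[
\ip{\nu}{\nu'}=\frac{\ip{x_j}{x_l}-\cos r_{ij}\cos r_{il}}{\sin r_{ij}\sin r_{il}}\le\frac{\cos r_{jl}-\cos r_{ij}\cos r_{il}}{\sin r_{ij}\sin r_{il}}=C_{jl}.
\]

For (b), compactness, \eqref{eq_sat} and (a) show that the supremum of the integrand on $N_\eps$ tends to zero. It remains to show that the set where it is positive has measure $O(\eps^2)$. On this set the inner product lies in $[C_{jl},(1+C_{jl})/2]$ for small $\eps$. Cover the sphere by finitely many closed caps of a small radius $\tau$. Consider the points of the set that lie in a given cap $D$ and whose nearest points in $E_{ij}$ and $E_{il}$ lie in given caps $D'$ and $D''$. If such a point exists, the gradients of $d(\cdot,E_{ij}\cap D')$ and $d(\cdot,E_{il}\cap D'')$ stay, on $D$, within $O(\tau)$ of two unit vectors whose inner product lies in that interval. For a fixed small $\tau$, these two functions and $n-2$ linear functions form a bi-Lipschitz chart of $D$. The points under consideration therefore have measure $O(\eps^2)$.
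\end{proof}

We now recall the needle decomposition \citep[Theorems 1.4 and 2.10]{klartag}. For a $1$-Lipschitz function $f$ on $\Sn$, a transport ray is a maximal geodesic segment on which $f$ grows at unit speed. A needle is the relative interior of a nondegenerate ray. Its points lie on no other ray, and $\nabla f$ is its unit tangent. We parametrize the needle with index $q$ as $\gamma_q:I_q\to\Sn$, with $f(\gamma_q(t))=t$. There are a measure $dq$ and smooth positive functions $h_q$ on $I_q$ such that, on the union of the needles,
\begin{equation}
\label{eq_needle}
d\mu=h_q(t)\,dt\,dq,\qquad \big(h_q^{1/(n-1)}\big)''+h_q^{1/(n-1)}\le0 .
\end{equation}
This union is covered by countably many sets, on each of which $f$ and $\nabla f$ agree with a $C^{1,1}$ function and its gradient. The endpoints of nondegenerate rays form a null set \citep{feldman,klartag}.

We apply this to $f=f_{ij}$ and write $r=r_{ij}$. Since $f$ is a signed distance, the needles cover almost all of $\{f\ne0\}$, and $0$ lies in the closure of each $I_q$. Sturm comparison in \eqref{eq_needle} gives $h_q'\le(n-1)\cot t\,h_q$ for $t>0$. Consequently,
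\begin{equation}
\label{eq_dom}
h_q'(t)\le Mh_q(t),\qquad h_q(t)\le M\int_{I_q}h_q,\qquad t\in I_q\cap[r/4,3r/4],
\end{equation}
and the last bound is integrable in $q$. The same holds for $f_{ji}$, whose needles are those of $f_{ij}$ reversed.

Let $\mathcal Q_{ij}$ be the set of needles whose closure contains a point $x_i\in A_i$ with $f(x_i)=r/2$. By the equality case of \eqref{eq_chain}, such a needle contains the parameter interval $(-r/2,r/2)$, and its closure contains a point $x_j\in A_j$ with $f(x_j)=-r/2$. Thus $\mathcal Q_{ij}=\mathcal Q_{ji}$. Let $h_q^i$ and $h_q^j$ be the limits of $h_q$ at $x_i$ and $x_j$. The unit tangent at $x_i$ that points away from $x_j$ is
\begin{equation}
\label{eq_nu}
\nu=\frac{\cos r\,x_i-x_j}{\sin r}.
\end{equation}
Call $q\in\mathcal Q_{ij}$ \emph{regular at $i$} if $r/2\in I_q$ and $u_{il}(x_i)>0$ for all $l\ne i,j$.

\begin{lemma}
\label{lem_balance}
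For almost every $q\in\mathcal Q_{ij}$, we have $w_i(x_i)h_q^i=w_j(x_j)h_q^j$, and $q$ is regular at both $i$ and $j$ if this value is positive.
\end{lemma}

\begin{proof}
Say that a needle of $f_{ij}$ \emph{enters} $A_i$ if $\gamma_q(t)\in A_i$ along a sequence $t\downarrow r/2$. We claim that almost every such needle is regular at $i$. Suppose that $u_{il}(x_i)=0$ with $l\ne j$. By Lemma \ref{lem_corner}(a) and its proof, $A_i$ avoids an open cap that has $x_i$ on its boundary, with outer normal $\nu'\ne\nu$. Since the needle enters $A_i$, we also have $\nu'\ne-\nu$. The points $\gamma_q(r/2)$ are covered by countably many $C^{1,1}$ hypersurfaces that are normal to the needles at those points. The cap cuts the hypersurface through $x_i$ transversally, so $x_i$ is not a density point of $A_i$ in that hypersurface. Such points therefore have zero $(n-1)$-dimensional measure. The normal exponential map of a $C^{1,1}$ hypersurface is locally Lipschitz, so their needles cover a null set. This proves the claim.

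Let $\sigma_{ij}$ and $\sigma_{ij}'$ be the images under $q\mapsto x_i$ of the finite measures
\[
w_i(x_i)h_q^i\,dq\qquad\text{and}\qquad w_j(x_j)h_q^j\,1\{q\text{ is regular at }j\}\,dq
\]
on $\mathcal Q_{ij}$. Fix a compact set $K\subset A_i$. Add to $A_i$ the closed $s$-neighborhood of $K$, and remove from each other $A_j$ the points at distance less than $r_{ij}+s$ from $K$. The new tuple is admissible.

The added set contains the segments $\gamma_q([r_{ij}/2-s,r_{ij}/2))$ for all $q\in\mathcal Q_{ij}$ with $x_i\in K$. A point of such a segment has $x_i$ as its unique nearest point in $A_i$. By Lemma \ref{lem_corner}(a), segments with different $j$ are therefore disjoint. So $\theta_iV_i$ increases by at least $s\sum_j\sigma_{ij}(K)-o(s)$.

The set removed from $A_j$ lies in $\{-r_{ij}/2-s<f_{ij}\le-r_{ij}/2\}$. Suppose that a needle meets it in positive length for arbitrarily small $s$. Then the needle enters $A_j$, and $\gamma_q(-r_{ij}/2)$ is within distance $r_{ij}$ of a point of $K$. That point lies on the same ray, so $q\in\mathcal Q_{ij}$ and $x_i\in K$. By the claim and \eqref{eq_dom}, $\theta_jV_j$ decreases by at most $s\sigma_{ij}'(K)+o(s)$.

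Maximality now gives $\sum_j\sigma_{ij}\le\sum_j\sigma_{ij}'$ as measures, for every $i$. On the other hand, the total mass of $\sigma_{ij}'$ is at most that of $\sigma_{ji}$. Summing over $i$ shows that all these inequalities are equalities. In particular, almost every needle with $h_q^j>0$ is regular at $j$, and likewise at $i$. The endpoint $x_i$ of a needle that is regular at $i$ determines both $j$ and $q$. Hence the identity $\sum_j\sigma_{ij}=\sum_j\sigma_{ij}'$ holds needle by needle.
\end{proof}

We record three consequences. First, on a regular needle put
\[
H=-\frac{h_q'(r/2)}{h_q(r/2)},\qquad \lambda=\Big(\frac{w_i(x_i)}{w_j(x_j)}\Big)^{1/(n-1)}.
\]
With $y=h_q^{1/(n-1)}$, the function $y'(t)\sin(t+r/2)-y(t)\cos(t+r/2)$ is nonincreasing on $(-r/2,r/2)$ by \eqref{eq_needle}. Since $y(-r/2)=\lambda y(r/2)$, this gives
\begin{equation}
\label{eq_H}
H\ge(n-1)\frac{\lambda-\cos r}{\sin r}.
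\end{equation}

Second, integrals over thin layers can be computed on regular needles alone. Suppose that $F_\eps$ vanishes unless $|u_{ij}|\le M\eps$ and $u_{il}\ge-M\eps$ for all $l$, and that $\int|F_\eps(\gamma_q(t))|\,dt\le M$ on every needle of $f_{ij}$. Suppose also that this integral, taken without absolute values, tends to $F(q)$ on every needle that is regular at $i$. Then
\begin{equation}
\label{eq_layer}
\int F_\eps\,d\mu\longrightarrow\int_{\mathcal Q_{ij}}F(q)\,h_q^i\,dq .
\end{equation}
This is dominated convergence, by \eqref{eq_dom}. A needle outside $\mathcal Q_{ij}$ misses the layer for small $\eps$, by \eqref{eq_sat}, and almost every other needle that is not regular has $h_q^i=0$. We abbreviate $\sum_{j\ne i}\int_{\mathcal Q_{ij}}F\,h_q^i\,dq$ to $\int_{\partial A_i}F$, with functions on the sphere evaluated at $x_i$.

Third, let $\chi$ be a smooth function that increases from $0$ to $1$ on $[-1,1]$ and is constant on either side. Then $\prod_j\chi(u_{ij}/\eps)$ tends to $1_{A_i}$ almost everywhere. Applying \eqref{eq_layer} to its gradient gives, for every smooth vector field $X$,
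\begin{equation}
\label{eq_green}
\int_{A_i}\dv X\,d\mu=-\int_{\partial A_i}\ip{X}{\nu}.
\end{equation}

\subsubsection*{Step 3: the second variation}

Let $\zeta$ be a random vector in the span of the $P_i$, with identity covariance and a smooth, radial, compactly supported density. Put $\xi=\eps\zeta$. Let $O$ be the rotation obtained by exponentiating the map $x\mapsto\ip{x}{\Pi\xi}e-\rho(x)\Pi\xi$. By Section \ref{subsec_def}, the sets $OA_i^\xi$ form an admissible tuple. Put
\[
\Delta_i=\theta_i\{V_i(OA_i^\xi)-V_i(A_i)\}.
\]

Fix $i$ and drop it from $A_i$, $u_{ij}$, $t_{ij}$, $P_i$, $C^{(i)}$, $\theta_i$, $g_i$ and $w_i$. Write $\ell(x)=\ip{g}{x}$, $\rho'=\ip{e}{\nu}$, $Z_0=\ip{P}{\zeta}$ and $Z_j=\ip{t_j}{\zeta}$. The vector $Z=(Z_j)_{j\ne i}$ has covariance $C$ and is uncorrelated with $Z_0$.

Let $p=\eps Z_0$. We change variables by the M\"obius map
\[
y=T(x)=\frac{x-\rho(x)e+(\rho(x)\cosh p+\sinh p)e}{\cosh p+\rho(x)\sinh p}.
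\]
Up to errors $O(\eps^3)$, the components of $B_{ij}(x,P)$ are $\tilde x=x+pe+\frac12\|\xi_{ij}\|^2\rho(x)e$ and $\tilde P=P+(\rho(x)+p/2)\xi_{ij}$, where $\xi_{ij}=pP+\eps Z_jt_j$. Also $\rho(x)=\rho(y)-p(1-\rho(y)^2)+O(\eps^2)$. With $\rho$ evaluated at $y$ from now on, it follows that
\[
X_{ij}(x)=y+\tfrac12\eps^2Z_j^2\rho\nabla\rho+O(\eps^3),\qquad
\varphi_{ij}(x)=\eps Z_j\rho-\tfrac12\eps^2Z_0Z_j+O(\eps^3).
\]
Hence $D:=T(A^\xi)$ has the form $\{u_j+\eps Z_j\rho+\eps^2a_j\ge0\text{ for all }j\}$, with bounded functions $a_j$. At the endpoint $x_i$ of a regular needle, the nearest point of $E_{ij}$ is unique, so $\nabla u_j\to\nu$ as we approach $x_i$. Therefore
\begin{equation}
\label{eq_a}
a_j(y)\to\tfrac12Z_j^2\rho\rho'-\tfrac12Z_0Z_j\qquad\text{as }y\to x_i,\ \eps\to0 .
\end{equation}

The Jacobian of $T^{-1}$ is $J^{n}$, where $J=(\cosh p-\rho\sinh p)^{-1}$. Since $g\in L\perp e$, we have $\theta V_i(OA^\xi)=\int_DW\,d\mu$, where
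\begin{align*}
W&=\theta J^n+J^{n+1}\{\ell-\eps\ip{g}{\zeta}(\rho-p)\}-\tfrac12\eps^2\ip{g}{\zeta}\ip{y}{\Pi\zeta}+O(\eps^3)\\
&=w+\eps W_1+\eps^2W_2+O(\eps^3).
\end{align*}
The coefficients satisfy
\begin{align*}
W_1&=\{(n\theta+(n+1)\ell)Z_0-\ip{g}{\zeta}\}\rho,\\
EW_2&=\Big(\frac{n\theta}2-\ip{g}{P}\Big)\big((n+1)\rho^2-1\big)+\frac{n+1}2\,\ell\,\big((n+2)\rho^2-1\big)-\frac\ell2 .
\end{align*}
Let $D_0=\{u_j+\eps Z_j\rho\ge0\text{ for all }j\}$. Then $\Delta_i=\Gamma_1+\Gamma_2+\Gamma_3+\Gamma_4$, where
\begin{align*}
\Gamma_1&=\int_A(W-w)\,d\mu,&\Gamma_2&=\int(1_D-1_{D_0})W\,d\mu,\\
\Gamma_3&=\int(1_{D_0}-1_A)(W-w)\,d\mu,&\Gamma_4&=\int(1_{D_0}-1_A)w\,d\mu .
\end{align*}

For $\Gamma_1$, we use \eqref{eq_green} with the identities
\begin{gather*}
\dv(\rho\nabla\rho)=1-(n+1)\rho^2,\qquad \dv(\ell\rho\nabla\rho)=\ell\,(1-(n+2)\rho^2),\\
\dv(\rho^2\nabla\ell-\ell\rho\nabla\rho)=-\ell .
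\end{gather*}
Since $EW_1=0$, they give
\begin{equation}
\label{eq_g1}
\eps^{-2}E\Gamma_1\to\int_{\partial A}\Big\{\Big(\frac n2w+\ell-\ip{g}{P}\Big)\rho\rho'-\frac12\rho^2\ip{g}{\nu}\Big\}.
\end{equation}

For $\Gamma_2$ and $\Gamma_3$, we change the constraints one index $j$ at a time. Along a needle of $f_{ij}$, the function $u_j+\eps Z_j\rho$ has derivative $1+O(\eps)$. Thus \eqref{eq_layer} applies for each $\zeta$, with bounds that are uniform in $\zeta$. Using \eqref{eq_a} and $E(Z_jW_1)=-\rho\ip{g}{t_j}$, we obtain
\begin{equation}
\label{eq_g23}
\eps^{-2}E\Gamma_2\to\frac12\int_{\partial A}w\rho\rho',\qquad
\eps^{-2}E\Gamma_3\to-\int_{\partial A}\rho^2\ip{g}{t_j}.
\end{equation}

The corners enter through $\Gamma_4$. The density of $Z$ has the form $\pi(s^TC^{-1}s)$. Define $\bar\pi(s)=\frac12\int_{s^TC^{-1}s}^\infty\pi$. Then $C\nabla\bar\pi(s)=-s\,\pi(s^TC^{-1}s)$, and integration by parts shows that $\bar\pi$ is a smooth, compactly supported probability density. For $a\in\R^{k-1}$, put
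\[
\chi_\eps(a)=\Pr(a+\eps Z\ge0),\qquad \psi(a)=\int1\{a+\eps s\ge0\}\,\bar\pi(s)\,ds,
\]
with inequalities taken coordinatewise. Denote partial derivatives of $\psi$ by subscripts. The identity for $\nabla\bar\pi$ gives $\partial_\eps\chi_\eps=\eps\sum_{j,l}C_{jl}\psi_{jl}$. We have $0\le\psi_j\le M/\eps$ and $|\psi_{jl}|\le M/\eps^2$, and $\psi_{jl}\ge0$ for $j\ne l$. The function $\psi_j$ vanishes unless $|a_j|\le M\eps$ and all coordinates of $a$ are at least $-M\eps$.

Let $\tilde u=(u_j/|\rho|)_{j\ne i}$. Since $Z$ is symmetric, $E\Gamma_4=\int(\chi_\eps(\tilde u)-1_A)w\,d\mu$. This tends to zero with $\eps$, and
\[
\frac1\eps\frac{d}{d\eps}E\Gamma_4=\sum_j\int\sum_lC_{jl}\psi_{jl}(\tilde u)\,w\,d\mu .
\]
Write $\nabla_j=\ip{\nabla u_j}{\nabla\,\cdot\,}$ for the derivative along the needles of $f_{ij}$, and put $\phi_j=|\rho|\psi_j(\tilde u)$. This function is nonnegative, and it is Lipschitz for fixed $\eps$. The chain rule gives, almost everywhere,
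\begin{equation}
\label{eq_split}
\sum_lC_{jl}\psi_{jl}=\nabla_j\phi_j+\Big(\sum_l\psi_{jl}\tilde u_l-\psi_j\Big)\nabla_j|\rho|+\sum_{l\ne j}\psi_{jl}\big(C_{jl}-\ip{\nabla u_j}{\nabla u_l}\big).
\end{equation}
We integrate the three terms against $w\,d\mu$. By Lemma \ref{lem_corner}(b), the integral of the last term is at least $-o(1)$.

On a regular needle and for small $\eps$, only the constraint $j$ matters in $\psi_j$. Substituting $s=\tilde u_j/\eps$, we find
\[
\int\psi_j\,dt\to|\rho(x_i)|,\qquad \int\sum_l\psi_{jl}\tilde u_l\,dt\to-|\rho(x_i)| .
\]
When $\rho(x_i)=0$, both limits are zero because the integrands are $O(1/\eps)$ and are supported on a set of length $o(\eps)$. By \eqref{eq_layer}, the middle terms in \eqref{eq_split} contribute $-2\int_{\partial A}w\rho\rho'$ in the limit.

For the first term, $\phi_j$ vanishes on the part $t\le r_{ij}/4$ of each needle. The boundary term at the other end is nonnegative, so
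\[
\int(\nabla_j\phi_j)\,w\,h_q\,dt\ge-\int\phi_j\,(wh_q)'\,dt .
\]
By \eqref{eq_dom}, the right side is at least $-M\int\phi_jh_q\,dt$. This lower bound is dominated, and it tends to zero on almost every needle that is not regular. On a regular needle, the right side tends to $\rho^2(wH-\ip{g}{\nu})h_q^i$. Fatou's lemma and integration in $\eps$ now yield
\begin{equation}
\label{eq_g4}
\liminf_{\eps\to0}\eps^{-2}E\Gamma_4\ge\int_{\partial A}\Big\{\frac12\rho^2\big(wH-\ip{g}{\nu}\big)-w\rho\rho'\Big\}.
\end{equation}

Adding \eqref{eq_g1}, \eqref{eq_g23} and \eqref{eq_g4}, we get
\begin{equation}
\label{eq_cell}
\liminf_{\eps\to0}\frac{E\Delta_i}{\eps^2}\ge\int_{\partial A}\Big\{\frac w2\big(\rho^2H+(n-1)\rho\rho'\big)-\rho\,\ip{g}{\rho\nu-\rho'x_i+\rho t_j+\rho'P}\Big\}.
\end{equation}

By \eqref{eq_layer}, $\Delta_i/\eps$ converges boundedly to $\int_AW_1\,d\mu+\int_{\partial A}w\rho Z_j$, which is linear in $\zeta$. The reflection in $e^\perp$ shows that $\Delta_i$ is even in $\zeta$. The limit is therefore zero, and $E\Delta_i^2=o(\eps^2)$. Since $A$ maximizes \eqref{eq_obj}, Taylor's formula for $\Psi$ gives $\sum_iE\Delta_i\le o(\eps^2)$.

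We now restore the index $i$ and sum \eqref{eq_cell}. Write $\rho_i=\rho(x_i)$ and $\rho_j=\rho(x_j)$. By \eqref{eq_nu} and \eqref{eq_H},
\[
\rho^2H+(n-1)\rho\rho'\ge\frac{n-1}{\sin r_{ij}}(\lambda\rho_i^2-\rho_i\rho_j),\qquad
\rho\nu-\rho'x_i+\rho t_{ij}+\rho'P_i=-\frac{\Lambda_{ij}}{\sin r_{ij}},
\]
where $\Lambda_{ij}=\rho_i(x_j-P_j)-\rho_j(x_i-P_i)=-\Lambda_{ji}$. Let $m_{ij}$ be the image of $w_i(x_i)h_q^i\,dq$ under $q\mapsto(x_i,x_j)$. By Lemma \ref{lem_balance}, the sets $A_i$ and $A_j$ give the same measure, and exchanging them replaces $\lambda$ by $1/\lambda$. Adding their contributions, we arrive at
\begin{equation}
\label{eq_key}
\sum_{i<j}\frac1{\sin r_{ij}}\int\Big\{\frac{n-1}{2\lambda}(\lambda\rho_i-\rho_j)^2+\Big\langle\frac{\rho_ig_i}{w_i(x_i)}-\frac{\rho_jg_j}{w_j(x_j)},\ \Lambda_{ij}\Big\rangle\Big\}\,dm_{ij}\le0 .
\end{equation}

\subsubsection*{Step 4: removing the perturbation}

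Let $\delta\to0$. The constants in \eqref{eq_dom} depend only on $n$ and the distances, so the masses of the $m_{ij}$ stay bounded. Along a subsequence, these measures converge weakly, and the maximizers converge in the Hausdorff sense to a symmetric admissible tuple. We denote the limits by $m_{ij}$ and $A$ again. Upper semicontinuity gives $\mu(A_i)\ge v_i^*$, and maximality forces equality. Hence the indicators also converge in $L^1$. Moreover,
\[
w_i\to\theta_i^*,\qquad \lambda\to R_i/R_j,\qquad g_i/(\delta w_i)\to R_i\Pi z_i
\]
uniformly.

The second term in \eqref{eq_key} is $O(\delta)$, and the first is nonnegative. Thus, in the limit, $R_i\rho_i=R_j\rho_j$ almost everywhere for $m_{ij}$. Call this common value $\varrho$, and put $z=z_i-z_j$ and $\bar z=R_ix_i-R_jx_j$. Then $\Lambda_{ij}=\varrho(z-\bar z)/(R_iR_j)$. Also $\|\bar z\|=\|z\|$, because $d(x_i,x_j)=d(P_i,P_j)$. Drop the first term in \eqref{eq_key}, divide by $\delta$, and pass to the limit. Since $\ip{z}{z-\bar z}=\|z-\bar z\|^2/2$, the result is
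\[
\sum_{i<j}\int\frac{\varrho^2\,\|z-\bar z\|^2}{2R_iR_j\sin r_{ij}}\,dm_{ij}\le0 .
\]
Therefore
\begin{equation}
\label{eq_align}
R_ix_i-R_jx_j=z_i-z_j\qquad\text{for $m_{ij}$-almost every pair with }\rho(x_i)\ne0 .
\end{equation}
For such a pair, the identity $\|R_ix_i-z\|=R_j=\|R_iP_i-z\|$ gives $\ip{x_i-P_i}{z}=0$. So $x_i$ lies on the boundary of the cap with index $j$ in \eqref{eq_Glin}. By \eqref{eq_nu} and \eqref{eq_align}, the component of $z$ tangent to the sphere at $x_i$ is $R_j\sin r_{ij}\,\nu$. So $\nu$ is the inner normal of that cap.

Identify the open hemisphere $\{\rho>0\}$ with the open unit ball of $e^\perp$ by orthogonal projection. Since $L\subset e^\perp$, the $k-1$ caps that define $G_i=G_i(b)$ become half-spaces. Their boundaries cut the ball into convex chambers, one of which is the interior of $G_i$. Formula \eqref{eq_green} passes to the limit:
\[
\int_{A_i}\dv X\,d\mu=-\frac1{\theta_i^*}\sum_{j\ne i}\int\ip{X(x_i)}{\nu}\,dm_{ij}.
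\]
Together with \eqref{eq_align}, it shows that $1_{A_i}$ is almost everywhere constant on each chamber, and that it does not decrease when a wall is crossed into the corresponding half-space.

Since $\mu(A_i)>0$ and $A_i$ is closed, it contains a chamber. A generic segment from this chamber to the interior of $G_i$ crosses the walls one at a time, always into the half-spaces. Hence $A_i$ contains all chambers along the segment. By symmetry and closedness, $G_i\subset A_i$, and this holds for every $i$.

Suppose that $A_i$ contained a chamber other than that of $G_i$. Following the segment, it would contain a chamber adjacent to $G_i$ across a single wall, with index $j$ say. Take a generic point $x$ of the common face, and put $y=R_ix-z_i$. By \eqref{eq_Glin}, $\ip{y}{z_i}=\ip{y}{z_j}\ge\ip{y}{z_l}$ for all $l$. Consequently, $x'=(y+z_j)/R_j$ is a unit vector that lies in $G_j\subset A_j$. The pair $(x,x')$ satisfies the identity in \eqref{eq_align}, so $d(x,x')=r_{ij}$, and the geodesic from $x$ to $x'$ leaves the cap orthogonally. It enters the adjacent chamber, which thus contains points at distance less than $r_{ij}$ from $A_j$. This contradicts admissibility.

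Hence $\mu(A_i)=\mu(G_i(b))$ for all $i$. This is \eqref{eq_goal}, and Theorem \ref{thm2} follows.

\end{appendices}

\begin{thebibliography}{99}

\bibitem[Cecil(2008)]{cecil}
Cecil, T.~E. (2008). \emph{Lie Sphere Geometry}, 2nd edition. Springer.

\bibitem[Chung et~al.(1996)]{cgy}
Chung, F.~R.~K., Grigor'yan, A., and Yau, S.-T. (1996). Upper bounds for eigenvalues of the discrete and continuous Laplace operators. \emph{Advances in Mathematics}, 117:165--178.

\bibitem[Fawzi et~al.(2018)]{fawzi}
Fawzi, A., Fawzi, H., and Fawzi, O. (2018). Adversarial vulnerability for any classifier. \emph{Advances in Neural Information Processing Systems}, 31.

\bibitem[Feldman and McCann(2002)]{feldman}
Feldman, M. and McCann, R.~J. (2002). Monge's transport problem on a Riemannian manifold. \emph{Transactions of the American Mathematical Society}, 354:1667--1697.

\bibitem[Funano and Shioya(2013)]{funano}
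Funano, K. and Shioya, T. (2013). Concentration, Ricci curvature, and eigenvalues of Laplacian. \emph{Geometric and Functional Analysis}, 23:888--936.

\bibitem[Gilmer et~al.(2018)]{gilmer}
Gilmer, J., Metz, L., Faghri, F., Schoenholz, S.~S., Raghu, M., Wattenberg, M., and Goodfellow, I. (2018). Adversarial spheres. arXiv:1801.02774.

\bibitem[Gozlan and Herry(2018)]{gozlan}
Gozlan, N. and Herry, R. (2018). Multiple sets exponential concentration and higher order eigenvalues. arXiv:1804.06133.

\bibitem[Gromov(1999)]{gromov}
Gromov, M. (1999). \emph{Metric Structures for Riemannian and Non-Riemannian Spaces}. Birkh\"auser.

\bibitem[Hutchings(1997)]{hutchings}
Hutchings, M. (1997). The structure of area-minimizing double bubbles. \emph{Journal of Geometric Analysis}, 7:285--304.

\bibitem[Hutchings et~al.(2002)]{hmrr}
Hutchings, M., Morgan, F., Ritor\'e, M., and Ros, A. (2002). Proof of the double bubble conjecture. \emph{Annals of Mathematics}, 155:459--489.

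\bibitem[Klartag(2017)]{klartag}
Klartag, B. (2017). Needle decompositions in Riemannian geometry. \emph{Memoirs of the American Mathematical Society}, 249. Theorem numbers refer to arXiv:1408.6322.

\bibitem[L\'evy(1951)]{levy}
L\'evy, P. (1951). \emph{Probl\`emes concrets d'analyse fonctionnelle}. Gauthier-Villars.

\bibitem[Milman(2025)]{milman}
Milman, E. (2025). Multi-bubble isoperimetric problems. arXiv:2510.07078.

\bibitem[Milman and Neeman(2022a)]{mn22}
Milman, E. and Neeman, J. (2022a). The Gaussian double-bubble and multi-bubble conjectures. \emph{Annals of Mathematics}, 195:89--206.

\bibitem[Milman and Neeman(2022b)]{mn25}
Milman, E. and Neeman, J. (2022b). The structure of isoperimetric bubbles on $\R^n$ and $\Sn$. arXiv:2205.09102.

\bibitem[Rankin(1955)]{rankin}
Rankin, R.~A. (1955). The closest packing of spherical caps in $n$ dimensions. \emph{Proceedings of the Glasgow Mathematical Association}, 2:139--144.

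\bibitem[Schmidt(1948)]{schmidt}
Schmidt, E. (1948). Die Brunn--Minkowskische Ungleichung und ihr Spiegelbild sowie die isoperimetrische Eigenschaft der Kugel in der euklidischen und nichteuklidischen Geometrie I. \emph{Mathematische Nachrichten}, 1:81--157.

\bibitem[Shioya(2016)]{shioya}
Shioya, T. (2016). \emph{Metric Measure Geometry}. European Mathematical Society.

\bibitem[Slepian(1962)]{slepian}
Slepian, D. (1962). The one-sided barrier problem for Gaussian noise. \emph{Bell System Technical Journal}, 41:463--501.

\bibitem[arXiv:2612.38858(2026)]{clusters}
L\'evy--Gromov isoperimetric inequalities for clusters (2026). Preprint, arXiv:2612.38858.

\end{thebibliography}

\end{document}
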